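\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\bB}{\overline B}
\newcommand{\bY}{\overline Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\newcommand{\dc}{\mathrm d^c}
\newcommand{\ii}{\mathrm i}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vol}{Vol}
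\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Weighted Goldman volume in arbitrary rank]{Localization of weighted Goldman volume on Hitchin components of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate an area-weighted Goldman volume of the Hitchin moduli space for every split real semisimple group, on closed oriented hyperbolic surfaces and orbifolds. A representation is weighted by the sum of $\pm e^{-s\mu}$ over its equivariant minimal surfaces, where $\mu$ is the shifted area and the sign is the parity of the Morse index. The integral converges absolutely and is a polynomial in $s^{-1}$ given by Segre classes on $\bM_{g,n}$. This extends Cao's formula for $\mathrm{SL}(3,\R)$ and gives ordinary volumes for the other groups of rank two. For closed surfaces and any rank, the volume of a sublevel set of the least area is bounded above and below by constant multiples of the corresponding polynomial. The signed sum is necessary in general: for every simple group of rank at least three, keeping only a surface of least area gives a strictly smaller integral on certain spheres with four cone points.
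\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine the area-weighted Goldman volume of the Hitchin moduli space of an arbitrary split real semisimple group, and compare it with the volume defined by surfaces of least area.

Let $G$ be the connected adjoint group of a split real semisimple Lie algebra $\fg=\fk\oplus\fp$ of rank $l$, and let $2=m_1\le\dots\le m_l$ be the degrees of its basic invariant polynomials. We fix an invariant form $\langle\cdot,\cdot\rangle$ which is a positive multiple of the Killing form on each simple ideal. Let $S$ be a closed oriented hyperbolic orbifold of genus $g$ with $n$ cone points, of orders $k_1,\dots,k_n$. Closed surfaces are the case $n=0$. We write $\cT$ for the Teichm\"uller space of $S$ and $\Mod$ for its pure mapping class group.

The Hitchin component $\Hit$ consists of the deformations of Fuchsian representations composed with the principal embedding $\PSL(2,\R)\to G$ \cite{Hitchin92,ALS}. It carries Goldman's symplectic form $\omega_G([A],[B])=\int_S\langle A\wedge B\rangle$ \cite{Goldman84}. The quotient $\cH=\Hit/\Mod$ can have infinite volume, even after restriction to its thick part \cite{AKKLJ}, so an analogue of the Weil--Petersson volume requires a weight.

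Minimal surfaces provide such a weight. For $\rho\in\Hit$ and $X\in\cT$, let $E_\rho(X)=\frac12\int_X|\dd f|^2$ be the energy of the $\rho$-equivariant harmonic map $f$ to the symmetric space $G/K$. The critical points of $E_\rho$ correspond to equivariant minimal surfaces, and the critical values are their areas. Labourie proved that $E_\rho$ is proper \cite{Labourie08}. Its critical point is unique in rank two \cite{Schoen,Loftin,Labourie17}, and then $\Hit$ is a holomorphic vector bundle over $\cT$. Cao \cite{Cao} used rotation in the fibers of this bundle to compute the weighted volume for $\mathrm{SL}(3,\R)$ and $n=0$. In rank at least three, uniqueness fails by work of Sagman and Smillie \cite{SS}. We show that an exact formula nevertheless holds in every rank.

\subsection{The weighted volume}

Let $x$ be the principal semisimple element, on which every simple root equals one. Put
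$$
 c_G=\langle x,x\rangle,\qquad E_0=2\pi c_G|\chi(S)|,\qquad \mu(X,\rho)=E_\rho(X)-E_0 .
$$
Here $\chi(S)$ is the orbifold Euler characteristic, so $E_0$ is the area of a Fuchsian minimal surface. We shall see that $\mu\ge0$ at critical points and that $E_\rho$ is a Morse function for almost every $\rho$.

On the moduli stack of stable curves, with universal curve $\pi$ and sections $p_i$, consider the vector bundles
$$
 \E_m=\pi_*\,\omega_\pi^{\otimes m}\Bigl(\sum_{i=1}^n\lfloor m-m/k_i\rfloor\,p_i\Bigr)\longrightarrow\bM_{g,n},\qquad m\ge2 .
$$
Let $r_j$ be the rank of $\E_{m_j}$, and let $x_{j,a}$, $1\le a\le r_j$, be its Chern roots. We set
$$
 d=r_1=3g-3+n,\qquad r=r_2+\dots+r_l,\qquad N=d+r,
$$
and assume $r\ge1$. For $n=0$ this means $l\ge2$, and then $N=(g-1)\dim G$. With $\dd V_G=\omega_G^N/N!$, define
\begin{equation}\label{eq:Z}
 Z(s)=\int_{\cH}\ \sum_{X\in\Crit E_\rho}(-1)^{\ind X}e^{-s\mu(X,\rho)}\,\dd V_G(\rho),
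\end{equation}
where $\ind X$ is the Morse index. All integrals over quotients include the reciprocal orders of stabilizers. We write $\kappa_1$ for the logarithmic $\kappa$ class and $\psi_i$ for the cotangent classes.

\begin{thm}\label{thm:main}
For all $G$ and $S$ as above and every $s>0$, the sum and integral in \eqref{eq:Z} converge absolutely, and
\begin{equation}\label{eq:main}
 Z(s)=\int_{\bM_{g,n}}
 \frac{\exp\Bigl(2\pi^2c_G\bigl(\kappa_1-\sum_i\psi_i/k_i^2\bigr)\Bigr)}
 {\prod_{j=2}^l\prod_{a=1}^{r_j}\bigl(m_js/(2\pi)-x_{j,a}\bigr)}
 =:\sum_{k=0}^dA_k\,s^{-(r+k)} .
\end{equation}
If $n=0$, all the coefficients $A_0,\dots,A_d$ are strictly positive.
\end{thm}

The least area defines a second weight, and we put
$$
 \mu_{\min}(\rho)=\min_{X\in\cT}\mu(X,\rho),\qquad Z^{\min}(s)=\int_\cH e^{-s\mu_{\min}}\,\dd V_G .
$$
In rank two the sum in \eqref{eq:Z} has a single term, of index zero, by the uniqueness theorems \cite{Schoen} and \cite[Theorem~1.1.1]{Labourie17}, applied to a surface covering $S$. This gives the following corollary.

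\begin{cor}\label{cor:rank-two}
Let $G$ be $\PSL(3,\R)$, $\mathrm{PSp}(4,\R)$, the split group $G_2$, or $\PSL(2,\R)^2$ with the same form on both factors. Then $Z^{\min}(s)$ is given by \eqref{eq:main}.
\end{cor}

For $\PSL(3,\R)$ with the trace form, $c_G=2$ and $\mu_{\min}$ is three times the shifted Blaschke area. For this group and $n=0$, formula \eqref{eq:main} is \cite[Theorem~1.1]{Cao}. When all $k_i\ge3$, it realizes as volumes the marked polynomials $\mathcal V_{g,n}$ that enter the recursion of \cite{Cao}, evaluated at $x_i=-4\pi^2/k_i^2$. For $\PSL(2,\R)^2$ and $n=0$, the coefficient $A_d$ is a multiple of the Segre number which computes the Masur--Veech volume in \cite{CMS}. Other finiteness results for convex projective structures are due to Sun \cite{Sun} and to Li, Liu, Su, and Sun \cite{LLSS}.

\subsection{Area sublevels}

Let $\chi_\rho(\Lambda)$ be the Euler characteristic of $\{X\in\cT:\mu(X,\rho)\le\Lambda\}$, and put
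$$
 P(\Lambda)=\sum_{k=0}^dA_k\frac{\Lambda^{r+k}}{(r+k)!},\qquad
 V(\Lambda)=\Vol_G\{\rho\in\cH:\mu_{\min}(\rho)\le\Lambda\}.
$$

\begin{cor}\label{cor:euler}
For every $\Lambda\ge0$, we have $\int_\cH\chi_\rho(\Lambda)\,\dd V_G=P(\Lambda)$. In particular, $V=P$ for the groups of Corollary~\ref{cor:rank-two}.
\end{cor}

The same polynomial governs the ordinary volume $V$ in every rank.

\begin{thm}\label{thm:growth}
Let $S$ be a closed surface and $l\ge2$. There is a constant $C$ such that
$$
 C^{-1}P(\Lambda)\le V(\Lambda)\le CP(\Lambda)\quad\text{for all }\Lambda>0,
 \qquad\text{and}\qquad \lim_{\Lambda\downarrow0}\frac{V(\Lambda)}{P(\Lambda)}=1 .
$$
Thus $V(\Lambda)$ is finite, and its exact order of growth at infinity is $\Lambda^{(g-1)\dim G}$.
\end{thm}

One might hope that $V=P$ always. This is false for every simple group of rank at least three.

\begin{thm}\label{thm:failure}
Let $G$ be simple of rank at least three, and let $S$ be a sphere with four cone points, at least two of which have order at least three. Then $V\le P$, and $Z^{\min}(s)<Z(s)$ for every $s>0$.
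\end{thm}

Hence, for a simple group of rank at least two, $Z^{\min}$ satisfies \eqref{eq:main} on all $S$ if and only if the rank is two. The proof uses $d=1$. We do not decide whether $V=P$ for a closed surface without cone points in rank at least three.

\subsection*{Relation to earlier methods}

Symplectic reduction \cite{DH}, the radial potential, and its Legendre transform are used here as in \cite{Cao}. The estimates there rest on the scalar Wang equation and on nondegeneracy of the Goldman form over the bundle of cubic differentials. Neither is available for general $G$. We replace them by a one-sided bound for the Goldman form and a bound for the potential obtained from Donaldson's functional.

That the Goldman form has type $(1,1)$ on the space of minimal surfaces is a theorem of Collier, Toulisse, and Wentworth \cite[Theorem~F]{CTW}. Our one-sided bound is a weak form of their formula for the horizontal metric; see also \cite{Hitchin26,Tamburelli}. We include a short derivation to fix the constants. The cutoff argument is a variant of Mumford's theory of good metrics \cite{Mumford77}. Counting minimal surfaces by the parity of the index is standard in degree theory \cite{White}, and averaging Euler characteristics of sublevel sets is familiar for random fields \cite{AT}. Generic nondegeneracy of $E_\rho$ was proved for the groups $\PSL(m,\R)$ in \cite{DDKP}. The unstable surfaces in Theorem~\ref{thm:failure} come from an equivariant version of the method of \cite{MSS,SS}.

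\subsection*{Organization of the paper}

Section~\ref{sec:higgs} contains the identities and estimates over $\cT$. Section~\ref{sec:stable} describes their behavior near stable curves. The localization formula is proved in Section~\ref{sec:reduction}, and its coefficients are studied in Section~\ref{sec:exact}. Theorems~\ref{thm:growth} and~\ref{thm:failure} are proved in Sections~\ref{sec:growth} and~\ref{sec:failure}.

\section{Higgs bundles and the Goldman form}\label{sec:higgs}

The minimal surfaces of all Hitchin representations form a vector bundle over $\cT$. The Goldman form pulls back to a possibly degenerate form on this bundle, whose top power records the Morse index.

\subsection{Geometric data}

Write $S=\widehat S/\Gamma$, with $\widehat S$ a closed surface and $\Gamma$ finite. Objects on $S$ are $\Gamma$-invariant objects on $\widehat S$, and their integrals are divided by $|\Gamma|$. In particular, $\Hit$ is the fixed locus of $\Gamma$ in the Hitchin component of $\widehat S$ \cite{ALS}. The letters $c,C$ denote positive constants depending only on $G$, the invariant form, $S$, and fixed auxiliary choices.

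Let $(e_-,x,e_1)$ be a principal triple, and let $\fg_m$ be the $m$-eigenspace of $\ad x$ on $\fg_\C$. Complete $e_1$ to a basis of highest weight vectors $e_j\in\fg_{m_j-1}$, with $e_2,\dots,e_l$ orthogonal to $e_-$. Let $\cB\to\cT$ be the bundle with fiber $\bigoplus_jH^0(X,K_X^{m_j})$. The Hitchin section assigns to $(X,q)\in\cB$ the Higgs field
$$
 \Phi=e_-+\sum_jq_je_j\quad\text{on}\quad\bigoplus_m\fg_m\otimes K_X^m,
 \qquad\text{so that}\quad \langle\Phi,\Phi\rangle=2\langle e_-,e_1\rangle q_1 .
$$
This bundle splits holomorphically into subbundles, which we denote by $\fk_\C$ and $\fp_\C$, and $\Phi$ takes values in $\fp_\C$. The harmonic metric gives a Chern connection $\nabla$ and a parallel conjugation. The form $\langle\cdot,\cdot\rangle$ is negative on the real part of $\fk_\C$ and positive on that of $\fp_\C$. The connection $\nabla+\Phi+\overline\Phi$ is flat, and we write $\hol(X,q)$ for its holonomy.

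We use the following known facts.
\begin{enumerate}
\item[(H1)] The harmonic metric depends smoothly on $(X,q)$, and $(X,q)\mapsto(X,\hol(X,q))$ is an equivariant diffeomorphism $\cB\to\cT\times\Hit$ \cite{Hitchin92,ALS,CTW}.
\item[(H2)] The energy is $E=\ii\int_X\langle\Phi\wedge\overline\Phi\rangle$. The differential of $E_\rho$ at $X$ is a fixed nonzero multiple of $q_1\in T_X^*\cT$ \cite{Labourie08}.
\item[(H3)] For $\rho$ in a compact set and a fixed $T$, the sets $\{E_\rho\le T\}$ lie in a common compact subset of $\cT$ \cite{Labourie08}, \cite[proof of Lemma~4.10]{SS}. Hence $\Mod$ acts properly on $\Hit$.
\item[(H4)] On the zero section, $E=E_0$ and $\hol^*\omega_G$ equals $\omega_0=c_G\,\omega_\WP$, where $\omega_\WP=\sum\dd\ell_i\wedge\dd\vartheta_i$ in Fenchel--Nielsen coordinates \cite{Goldman84}; see \cite[\S2]{Cao} for the normalization.
\end{enumerate}

By (H2), the minimal surfaces form the subbundle
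$$
 p\colon\cW=\{q_1=0\}\longrightarrow\cT ,
$$
which has rank $r$. We put $\omega=\hol^*\omega_G$ and $\mu=E-E_0$, and we omit $p^*$ from the notation for forms on the base. The group $\C^*$ acts by $t\cdot q=(t^{m_j}q_j)_j$. The gauge transformation $t^x$ carries $t\Phi_q$ to $\Phi_{t\cdot q}$. Let $\xi$ be the generator of $e^{\ii\theta}$, and let $\mathcal R$ be that of the real dilations. Thus $\xi=I\mathcal R$, where $I$ is the complex structure.

\subsection{Variation of the flat connection}

The Teichm\"uller norm $\|\cdot\|_T$ of a tangent vector to $\cT$ is the infimum of $\|\nu\|_\infty$ over its smooth Beltrami representatives $\nu$.

\begin{prop}\label{prop:variation}
On $\cW$, the form $\omega$ has type $(1,1)$, is negative definite on the fibers, and satisfies $\iota_\xi\omega=\dd\mu$. These three assertions also hold on each fiber of $\cB$. For $v\in T^{1,0}\cW$,
\begin{equation}\label{eq:one-sided}
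 -\ii\,\omega(v,\bar v)\le E\,\|p_*v\|_T^2 .
\end{equation}
\end{prop}

\begin{proof}
Pull the universal curve back to $\cW$, with holomorphic coordinates $z$ on the curve and $w^i$ on $\cW$. Then $\Phi=\phi\,\dd z$ with $\phi$ holomorphic in $(z,w)$, and $\nabla$ extends as the Chern connection on the total space.

Let $\nu$ represent $p_*v$. Choose a smooth lift $\tilde v=v+b\,\partial_z$ along $X$ with $b_{\bar z}=\nu$, and a smooth complex complement to the vertical tangent bundle containing $\tilde v$. This complement is the kernel of a form $\vartheta=\dd z-\sum b_i\,\dd w^i$. The real connection $\nabla+\phi\vartheta+\bar\phi\bar\vartheta$ restricts to the flat connection on every curve. The derivative of holonomy along $v$ is therefore represented by the contraction $\dot D_v$ of its curvature with $\tilde v$, restricted to $X$.

Since $\vartheta(\tilde v)=\bar\vartheta(\tilde v)=0$, the quadratic terms of the curvature do not contribute. Moreover, $\nabla_{\tilde v}\bar\phi=0$ and $\iota_{\tilde v}\dd\bar\vartheta|_X=0$, while $\iota_{\tilde v}\dd\vartheta|_X=\dd b|_X$. Thus
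$$
 \dot D_v=\alpha+\psi+\nu\Phi,\qquad
 \alpha=\iota_{\tilde v}F_\nabla|_X\in\Omega^{0,1}(\fk_\C),\qquad
 \psi=(\nabla_{\tilde v}\phi+b_z\phi)\,\dd z\in\Omega^{1,0}(\fp_\C),
$$
and $\nu\Phi\in\Omega^{0,1}(\fp_\C)$. Differentiating $\langle\phi,\phi\rangle=0$ gives $\langle\psi,\Phi\rangle=0$. For two vectors of type $(1,0)$, it follows that
$$
 \omega(v,v')=\int_X\langle\psi\wedge\nu'\Phi\rangle+\langle\nu\Phi\wedge\psi'\rangle=0 .
$$
Hence $\omega$ has type $(1,1)$.

With $\|\eta\|^2=|\int_X\langle\eta\wedge\bar\eta\rangle|$, the types of the three summands and the signs of the invariant form give
$$
 -\ii\,\omega(v,\bar v)=\|\nu\Phi\|^2-\|\alpha\|^2-\|\psi\|^2\le E\,\|\nu\|_\infty^2 .
$$
This proves \eqref{eq:one-sided}. For a vertical $v\ne0$ we take $\nu=0$. Then $\dot D_v\ne0$ by (H1), so the left side is negative.

The variation along $\xi$ is represented by $\ii(\Phi-\overline\Phi)$, so $\omega(\xi,v)=\ii\int_X\langle\psi\wedge\overline\Phi\rangle$. On the other hand, $E$ is the fiber integral of $\ii\langle\phi\vartheta\wedge\bar\phi\bar\vartheta\rangle$. The same contraction gives
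$$
 \dd E(v)=\ii\int_X\langle(\psi+\nu\Phi)\wedge\overline\Phi\rangle=\omega(\xi,v).
$$
The equation $q_1=0$ was used only in terms containing $\nu$, so the argument also applies on a fiber of $\cB$.
\end{proof}

In particular, $\omega$ and $\mu$ are invariant under the circle.

\subsection{The radial potential}

We use $\dc f=-\dd f\circ I$, so that $\dd\dc=2\ii\partial\bar\partial$. Since $\mu(t\cdot q)$ is smooth in $(t,q)$ and vanishes at $t=0$, the formula
$$
 F(q)=\int_0^1\mu(t\cdot q)\,\frac{\dd t}t
$$
defines a smooth circle-invariant function on $\cW$, with $\mathcal RF=\mu$.

\begin{prop}\label{prop:potential}
For $q\ne0$, the function $t\mapsto\mu(t\cdot q)$ increases from $0$ to $\infty$, with positive derivative for $t>0$. We have $\omega=\omega_0-\dd\dc F$, and
\begin{equation}\label{eq:two-estimates}
 E\ge c\sum_j\int_X|q_j|^{2/m_j},\qquad 0\le F\le C\sum_j\|q_j\|_{L^2}^2 ,
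\end{equation}
where the $L^2$ norms use the hyperbolic metric. The constants are independent of $X$.
\end{prop}

\begin{proof}
Each $q_j$ is a homogeneous invariant polynomial of degree $m_j$ in $\Phi$. Evaluating it in a unitary frame proves the first estimate. By Proposition~\ref{prop:variation}, $\mathcal R\mu=-\omega(\mathcal R,I\mathcal R)>0$ off the zero section. These two facts give the first assertion and $F\ge0$.

As $\omega$ has type $(1,1)$, we have $\iota_{\mathcal R}\omega=-\dc\mu$. The Lie derivative of $\omega$ along $\mathcal R$ is therefore $-\dd\dc\mu$. Integration along the holomorphic dilations from $t=0$ to $t=1$ gives $\omega=\omega_0-\dd\dc F$.

For the upper bound, regard $\Phi$ and $x$ as endomorphisms of the holomorphic bundle $\bigoplus\fg_m\otimes K_X^m$, which does not depend on $q$. Scale the trace on each simple ideal so that it induces $\langle\cdot,\cdot\rangle$. Let $h_q$ be the harmonic metric. Donaldson's functional $M(h)$ is defined by $M(h_0)=0$ and $\dot M=\ii\int_X\tr(h^{-1}\dot h\,F_h)$. The functional
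$$
 \mathcal D_q(h)=M(h)+\|\Phi_q\|_h^2
$$
is convex along geodesics of Hermitian metrics, and its critical points solve $F_h+[\Phi,\Phi^{*}]=0$ \cite{Simpson88}. Thus $h_q$ minimizes it.

Put $\mathcal F(q)=\mathcal D_q(h_q)$. We have $\mathcal R\Phi=\Phi+[x,\Phi]$, and the variation of the critical metric does not contribute to the derivative of $\mathcal F$. Therefore
$$
 \mathcal R\mathcal F=2E+2\re\,\ii\!\int_X\tr\bigl(x[\Phi,\Phi^*]\bigr)=2E-2\re\,\ii\!\int_X\tr(xF_{h_q}).
$$
The last integral does not depend on the metric, because $x$ is holomorphic and $F_{h_q}-F_{h_0}$ is $\bar\partial$-exact. Evaluation at $q=0$ now gives $\mathcal R\mathcal F=2(E-E_0)$, and so $2F=\mathcal F-E_0$. Since the grading is orthogonal for $h_0$,
$$
 2F(q)\le\mathcal D_q(h_0)-E_0=\Bigl\|\sum_jq_je_j\Bigr\|_{h_0}^2 .
$$
The metric $h_0$ is induced by the hyperbolic metric and fixed inner products on the $\fg_m$, which proves the estimate.
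\end{proof}

\subsection{Orientation and the Morse index}

\begin{prop}\label{prop:index}
The map $\hol\colon\cW\to\Hit$ is a local diffeomorphism near the zero section. For almost every $\rho$, the function $E_\rho$ is Morse. At a nondegenerate critical point $X$, the form $(-1)^r\omega^N$ has sign $(-1)^{\ind X}$ in the complex orientation of $\cW$.
\end{prop}

\begin{proof}
Choose global real coordinates $X^i$ on $\cT$. By (H1) and (H2), the equations $\partial E/\partial X^i=0$ cut out $\cW$ transversally in $\cT\times\Hit$. Dividing $\bigwedge_i\dd X^i\wedge\dd V_G$ by $\bigwedge_i\dd(\partial E/\partial X^i)$ gives a nowhere vanishing top form $\Upsilon$ on $\cW$, with
$$
 \omega^N/N!=\det(\Hess E_\rho)\,\Upsilon .
$$
Thus the critical points of $\hol$ are exactly the degenerate critical points of the energies. Sard's theorem gives the second assertion.

Along the zero section, circle invariance makes the base and the fiber $\omega$-orthogonal. The form $\omega$ is positive on the base and negative on the fiber. Hence $(-1)^r\omega^N>0$ there, and $\hol$ is a local diffeomorphism. Every $E_\rho$ attains its minimum at a point of $\cW$, where $\mu\ge0$. The points of the zero section are therefore minima, and their Hessians are positive definite. So $(-1)^r\Upsilon$ is positive on the zero section, and hence on the connected manifold $\cW$.
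\end{proof}

By the area formula, for a Borel function $\varphi$ on $[0,\infty)$,
\begin{equation}\label{eq:area-formula}
\begin{aligned}
 \int_\cH\sum_{X\in\Crit E_\rho}|\varphi(\mu)|\,\dd V_G&=\int_{\cW/\Mod}|\varphi(\mu)|\,\frac{|\omega^N|}{N!},\\
 \int_\cH\sum_{X\in\Crit E_\rho}(-1)^{\ind X}\varphi(\mu)\,\dd V_G&=(-1)^r\int_{\cW/\Mod}\varphi(\mu)\,\frac{\omega^N}{N!}.
\end{aligned}
\end{equation}
The second identity holds whenever the integrals in the first are finite.

\section{Differentials on stable curves}\label{sec:stable}

We pass to a smooth projective base and restate the preceding estimates in terms of its boundary divisor.

\subsection{A compactified base}

The cover $\widehat S\to S$ determines a component of the proper stack of admissible $\Gamma$-covers, which maps onto $\bM_{g,n}$ with finite fibers \cite{ACV}. For an admissible cover $\widehat C\to C$, the dualizing sheaf of $\widehat C$ is the pullback of that of $C$, twisted by the ramification divisor over the marked points. Hence the invariant direct image of $\omega_{\widehat C}^{\otimes m}$ is $\omega_C^{\otimes m}(\sum\lfloor m-m/k_i\rfloor p_i)$.

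The curve $\widehat C$ is semistable of genus at least two, so $H^1(\widehat C,\omega_{\widehat C}^{\otimes m})=0$ for $m\ge2$. It follows that $\E_m$ is a vector bundle, and that its pullback is the bundle of invariant $m$-differentials on $\widehat C$. Squaring the class of the relative dualizing sheaf gives
\begin{equation}\label{eq:kappa}
 \kappa_1(\widehat C)=|\Gamma|\Bigl(\kappa_1-\sum_i\psi_i/k_i^2\Bigr).
\end{equation}
Stabilizing $\widehat C$ changes neither this class nor the bundles of differentials.

By a finite cover and resolution of singularities, choose a smooth projective variety $\bB$ with a generically finite surjection to this component. We may assume that $\Delta=\bigcup\Delta_i\subset\bB$ is a simple normal crossing divisor and that $B=\bB\setminus\Delta$ is finite \'etale over a dense open substack of $\mathcal M_{g,n}$. The bundle $\cW$ induces a bundle $\cW_B$ on $B$, which extends to $\bB$ as $\bigoplus_{j\ge2}\E_{m_j}$. We divide all integrals over $B$ and over bundles on $B$ by the degree of $B\to\mathcal M_{g,n}$, and likewise over $\bB$. With this convention, $\cW_B$ may replace $\cW/\Mod$ in \eqref{eq:area-formula}.

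Choose smooth Hermitian norms $|\cdot|$ on the bundles $\E_{m_j}$ over $\bB$. For $q\ne0$, define $\cN(q)>0$ by
$$
 \sum_{j\ge2}\cN(q)^{-2m_j}|q_j|^2=1 .
$$
This function is smooth, and $\cN(t\cdot q)=|t|\cN(q)$. Choose also smooth norms on $\mathcal O(\Delta_i)$ for which the canonical sections $\sigma_i$ satisfy $H_i:=-\log\|\sigma_i\|^2\ge2$, and put
$$
 u=1+\sum_i\log H_i .
$$
The function $u$ is proper on $B$.

\subsection{Estimates near the divisor}

We have $-\dd\dc\log H_i=H_i^{-2}\dd H_i\wedge\dc H_i-H_i^{-1}\dd\dc H_i$, and $\dd\dc H_i$ extends smoothly to $\bB$. Adding a large K\"ahler form on $\bB$ to $-\dd\dc u$ therefore gives a K\"ahler form $\beta$ on $B$ of Poincar\'e type. That is, near each point of $\Delta$ it is comparable to the Poincar\'e metric of a product of discs and punctured discs. It has finite volume and satisfies
\begin{equation}\label{eq:u}
 \dd u\wedge\dc u\le C\beta,\qquad\pm\,\dd\dc u\le C\beta .
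\end{equation}

\begin{prop}\label{prop:boundary}
After $\beta$ is multiplied by a constant, the following hold on $\cW_B$.
\begin{enumerate}
\item[(a)] $\omega\le(E_0+\mu)\beta$.
\item[(b)] $\omega_0=\alpha_0+\dd\dc f_0$, where $f_0$ is bounded and $\alpha_0$ is a smooth closed $(1,1)$-form on $\bB$ of class $2\pi^2c_G(\kappa_1-\sum\psi_i/k_i^2)$.
\item[(c)] $E\ge c\,\cN^2$.
\item[(d)] $F\le Ce^{Cu}\sum_j|q_j|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The universal cover of a product of discs and punctured discs in $B$ maps holomorphically to $\cT$. The Teichm\"uller metric is the Kobayashi metric \cite{Royden}, so its pullback is bounded by the Poincar\'e metric. A finite cover of $\bB$ and \eqref{eq:one-sided} give (a).

The Weil--Petersson form extends to the moduli space of stable curves as a current of class $2\pi^2\kappa_1$ with continuous local potentials \cite{Wolpert85}. Pull these potentials back by the family $\widehat C$ and patch them with a partition of unity. Their differences are pluriharmonic, so the remainder $\alpha_0$ is smooth. With (H4) and \eqref{eq:kappa}, this proves (b).

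On the compact set $\{\cN=1\}$ over $\bB$, the function $\sum_j\int|q_j|^{2/m_j}$ takes values in $(0,\infty]$. It is lower semicontinuous by Fatou's lemma, so it has a positive lower bound. Homogeneity and \eqref{eq:two-estimates} give (c).

In a family of stable curves, the hyperbolic metric is locally uniformly comparable to a smooth metric away from the nodes. On a collar $zw=t$, with $L=-\log|t|$, it is uniformly comparable to
$$
 \Bigl(\frac\pi L\csc\frac{\pi\log|z|}{\log|t|}\Bigr)^2\Bigl|\frac{\dd z}z\Bigr|^2\ \ge\ \frac{\pi^2}{L^2}\Bigl|\frac{\dd z}z\Bigr|^2 ;
$$
see \cite{Wolpert90}. On the collar, $q_j$ is $(\dd z/z)^{m_j}$ times a function bounded by $C|q_j|$. Its squared $L^2$ norm there is at most $CL^{2m_j-1}|q_j|^2$. Locally on $\bB$, the function $t$ vanishes only on $\Delta$, so $L\le C\sum H_i\le Ce^u$. Now (d) follows from \eqref{eq:two-estimates}.
\end{proof}

We write $[\beta]$ and $[\omega_0]$ for the classes on $\bB$ of the smooth parts of $\beta$ and $\omega_0$.

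\section{Reduction and vanishing of the boundary terms}\label{sec:reduction}

The reduced forms have potentials of size $O(u)$ and are bounded below by multiples of $\beta$. These two properties suffice to compute their top powers in cohomology.

\subsection{The reduced forms}

Let $\bY\to\bB$ be the weighted projective bundle, that is, the quotient of the complement of the zero section by $\C^*$. Let $Y$ be its restriction to $B$. These are complex orbifolds of dimension $D=N-1$. The form $\theta=\dd\dc\log\cN$ descends to $\bY$ and represents $2\pi h$, where $h=c_1(\mathcal O(1))$. On a fiber it is a positive multiple of the Levi form of the unit sphere. Hence $\bY$ is a compact K\"ahler orbifold.

For $\tau>0$, Proposition~\ref{prop:potential} identifies $\mu^{-1}(\tau)/S^1$ with $Y$. Let $\Omega_\tau$ be the form on $Y$ induced by $-\omega$.

\begin{prop}\label{prop:reduced}
There is a smooth function $f_\tau$ on $Y$, with $|f_\tau|\le C_\tau u$, such that
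$$
 \Omega_\tau=-\omega_0+\tau\theta+\dd\dc f_\tau .
$$
Moreover, $a\beta+\Omega_\tau\ge0$ for $a\ge E_0+\tau$.
\end{prop}

\begin{proof}
The function $F-\tau\log\cN$ has radial derivative $\mu-\tau$. On each $\C^*$-orbit it therefore attains its minimum exactly on $\mu^{-1}(\tau)$. Call this minimum $f_\tau$; it is smooth by the implicit function theorem.

The function $F-\tau\log\cN-f_\tau$ is nonnegative and vanishes on the level set. Its differential, and hence its $\dc$-derivative, vanishes at every point of that set. Thus its $\dd\dc$-derivative pulls back to zero on the level set. Together with $-\omega=-\omega_0+\dd\dc F$, this gives the formula.

On the level set, $F\ge0$, and $\cN$ is bounded above by Proposition~\ref{prop:boundary}(c). Hence $f_\tau\ge-C_\tau$. For the upper bound, evaluate $F-\tau\log\cN$ at a point of the orbit where $\cN=e^{-Ku}$, with $K$ a large constant. There $F\le C$ by Proposition~\ref{prop:boundary}(d), so $f_\tau\le C+K\tau u$.

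The maximal complex subspace of the tangent space to the level set maps complex linearly and isomorphically onto $TY$. The last assertion therefore follows from Proposition~\ref{prop:boundary}(a).
\end{proof}

\subsection{The divisor cutoff}

Call a form $\eta$ on $Y$ \emph{admissible} if it is semipositive and $\eta=\alpha+\dd\dc f$, where $\alpha$ is a smooth closed real $(1,1)$-form on $\bY$, and $f$ is smooth on $Y$ with $|f|\le Cu$.

\begin{lem}\label{lem:cutoff}
If $\eta_i=\alpha_i+\dd\dc f_i$, $1\le i\le D$, are real linear combinations of admissible forms, then their product is absolutely integrable and
$$
 \int_Y\eta_1\wedge\dots\wedge\eta_D=\int_{\bY}\alpha_1\wedge\dots\wedge\alpha_D .
$$
The analogous statement holds on $B$.
\end{lem}

\begin{proof}
Let $\hat\beta$ be the sum of $\beta$ and a K\"ahler form on $\bY$. It is admissible, and $\int_Y\hat\beta^D<\infty$. Take a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\zeta_R=\zeta(u/R)$. By \eqref{eq:u}, $\pm\dd\dc\zeta_R\le CR^{-1}\beta$ for $R\ge1$. This form is supported in $\{R\le u\le2R\}$.

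Let $T$ be a product of $D-1$ admissible forms with $\int_Y\hat\beta\wedge T<\infty$, and let $\eta=\alpha+\dd\dc f$ be admissible. Since $|f|\le CR$ on the support of $\zeta_R$, Stokes' theorem gives
$$
 \Bigl|\int_Y\zeta_R\,\dd\dc f\wedge T\Bigr|=\Bigl|\int_Yf\,\dd\dc\zeta_R\wedge T\Bigr|\le C\int_{\{u\ge R\}}\hat\beta\wedge T\longrightarrow0 .
$$
As $\pm\alpha\le C\hat\beta$, monotone and dominated convergence yield
\begin{equation}\label{eq:replace}
 \int_Y\eta\wedge T=\int_Y\alpha\wedge T<\infty .
\end{equation}
Starting from $\hat\beta^D$ and replacing one factor at a time, we find that every product of $D$ admissible forms is integrable. So \eqref{eq:replace} holds for every product $T$ of admissible forms.

Each $\alpha_i$ is a difference of K\"ahler forms on $\bY$. By multilinearity, \eqref{eq:replace} allows us to replace the $\eta_i$ by the $\alpha_i$ successively. The proof on $B$ is the same.
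\end{proof}

\subsection{The weighted integral}

For $a\in\R$, define
$$
 Q(a,\Lambda)=2\pi\int_0^\Lambda\!\int_{\bY}\exp\bigl(a[\beta]-[\omega_0]+2\pi\tau h\bigr)\,\dd\tau .
$$
The fiber integral of $h^k$ vanishes for $k<r-1$ and equals $\prod_{j\ge2}m_j^{-r_j}$ for $k=r-1$. Thus $Q$ is a polynomial of total degree at most $N$, divisible by $\Lambda^r$. By Lemma~\ref{lem:cutoff} on $B$, for fixed $a$ and $\Lambda\downarrow0$,
\begin{equation}\label{eq:Q-leading}
 Q(a,\Lambda)=b_0\Lambda^r\int_B\frac{(a\beta-\omega_0)^d}{d!}+O(\Lambda^{r+1}),
 \qquad b_0=\frac1{r!}\prod_{j\ge2}\Bigl(\frac{2\pi}{m_j}\Bigr)^{r_j}.
\end{equation}

\begin{prop}\label{prop:mass}
For all $a\in\R$ and $\Lambda\ge0$, we have, on $\cW_B$,
\begin{equation}\label{eq:mass}
 \int_{\{\mu\le\Lambda\}}\frac{(a\beta-\omega)^N}{N!}=Q(a,\Lambda),
 \qquad
 \int_{\{\mu\le\Lambda\}}\frac{|\omega^N|}{N!}\le C\Lambda^r(1+\Lambda)^d .
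\end{equation}
\end{prop}

\begin{proof}
The form $\eta=a\beta-\omega$ satisfies $\iota_\xi\eta^N/N!=-\dd\mu\wedge\eta^{D}/D!$. Integration over the circle orbits gives
$$
 \int_{\{\mu\le\Lambda\}}\frac{\eta^N}{N!}=2\pi\int_0^\Lambda\!\int_Y\frac{(a\beta+\Omega_\tau)^D}{D!}\,\dd\tau
$$
in the complex orientations, provided that $\eta^N$ is nonnegative or absolutely integrable. Nondegeneracy of $\eta$ is not needed. By Propositions~\ref{prop:boundary}(b) and~\ref{prop:reduced}, $a\beta+\Omega_\tau$ is a linear combination of admissible forms. Hence the right side is $Q(a,\Lambda)$ by Lemma~\ref{lem:cutoff}.

If $a\ge2(E_0+\Lambda)$, Proposition~\ref{prop:boundary}(a) gives $\eta\ge\pm\omega$ on $\{\mu\le\Lambda\}$, so
\begin{equation}\label{eq:domination}
 |\omega^N|\le(a\beta-\omega)^N .
\end{equation}
This proves the first identity for such $a$. It also bounds the absolute integral by $Q(2E_0+2\Lambda,\Lambda)\le C\Lambda^r(1+\Lambda)^d$. For arbitrary $a$, we have $\pm\eta\le a'\beta-\omega$ when $a'$ is large. So $\eta^N$ is absolutely integrable, and the first identity follows.
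\end{proof}

\begin{proof}[Proof of formula \eqref{eq:main} and Corollary~\ref{cor:euler}]
The polynomial bound in \eqref{eq:mass} makes $e^{-s\mu}|\omega^N|$ integrable, so \eqref{eq:area-formula} gives absolute convergence. Since $(-1)^r\omega^N=(-1)^d(-\omega)^N$,
$$
 Z(s)=(-1)^d\int_0^\infty e^{-s\Lambda}\,\partial_\Lambda Q(0,\Lambda)\,\dd\Lambda
 =(-1)^d\int_{\bY}\frac{e^{-[\omega_0]}}{y-h},\qquad y=\frac s{2\pi}.
$$
Put $\Pi(y)=\prod_{j\ge2}\prod_a(m_jy+x_{j,a})$. The tautological section of $\bigoplus_{j\ge2}\E_{m_j}\otimes\mathcal O(m_j)$ has no zeros, so $\Pi(h)=0$. Hence $\Pi(y)/(y-h)=(\Pi(y)-\Pi(h))/(y-h)$ is a polynomial in $h$ of degree $r-1$, with leading coefficient $\prod m_j^{r_j}$. Its fiber integral is $1$. Therefore
$$
 Z(s)=(-1)^d\int_{\bB}\frac{e^{-[\omega_0]}}{\prod_{j,a}(m_jy+x_{j,a})}
 =\int_{\bB}\frac{e^{[\omega_0]}}{\prod_{j,a}(m_jy-x_{j,a})},
$$
which is \eqref{eq:main}. Comparing coefficients gives $(-1)^dQ(0,\Lambda)=P(\Lambda)$.

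If the proper function $E_\rho$ is Morse, then $\chi_\rho(\Lambda)$ is the sum of $(-1)^{\ind X}$ over the critical points with $\mu\le\Lambda$. The corollary follows from \eqref{eq:area-formula} and \eqref{eq:mass}.
\end{proof}

\section{Exact computations}\label{sec:exact}

For closed surfaces, the integrand can be written in Hodge and $\kappa$ classes. This proves positivity of the coefficients and gives explicit volumes.

Let $n=0$, let $\E_1$ be the Hodge bundle with Chern classes $\lambda_i$, and put $S_k(m)=1^k+\dots+(m-1)^k$. In the Riemann--Roch formula for $\ch_k(\E_m)$, the boundary term is independent of $m$, and the coefficient of $\kappa_k$ is $B_{k+1}(m)/(k+1)!$, where $B_{k+1}$ is the Bernoulli polynomial \cite{Chiodo}. Thus $\ch_k(\E_m)-\ch_k(\E_1)=S_k(m)\kappa_k/k!$ for $k\ge1$. Mumford's relation $c_t(\E_1)c_{-t}(\E_1)=1$ \cite{Mumford83} then gives, as in \cite{CMS,Cao} for $m=2,3$,
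\begin{equation}\label{eq:hodge}
 c_{-t}(\E_m)^{-1}=\Bigl(\sum_it^i\lambda_i\Bigr)\exp\Bigl(\sum_{k\ge1}\frac{S_k(m)}k\,t^k\kappa_k\Bigr).
\end{equation}
In this notation, \eqref{eq:main} reads
$$
 Z(s)=\int_{\bM_g}e^{2\pi^2c_G\kappa_1}\prod_{j\ge2}t_j^{r_j}\,c_{-t_j}(\E_{m_j})^{-1},\qquad t_j=\frac{2\pi}{m_js}.
$$

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By \eqref{eq:hodge}, each $A_k$ is the integral of a polynomial in $\lambda$ and $\kappa$ classes with nonnegative coefficients. The coefficient of $\kappa_1^d$ is positive, and $\int\kappa_1^d>0$ because $\kappa_1$ is ample.

A monomial in $\kappa$ classes is the pushforward, from a fiber power of the universal curve, of a product of relative dualizing classes. These classes are nef, and so is the Hodge bundle. A product of Chern classes of a nef bundle and of nef divisor classes has nonnegative degree \cite[Theorem~2.5]{DPS}. Hence all other monomials contribute nonnegatively.
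\end{proof}

In rank two and genus two, put $m=m_2$, $t=2\pi/(ms)$, $a=2\pi^2c_G$, and $b=a+S_1t$. The intersection numbers on $\bM_2$ listed in \cite[\S8]{Cao} give
$$
 Z^{\min}(s)=\frac{t^{2m-1}}{17280}\Bigl(43b^3+57b^2t+(36S_2+21)\,bt^2+(5S_3+18S_2)\,t^3\Bigr).
$$
The expression in parentheses takes the following values. The second row agrees with \cite{Cao}.
$$
\begin{array}{c|c|l}
 G&m&\\ \hline
 \PSL(2,\R)^2&2&43a^3+186a^2t+300at^2+180t^3\\
 \PSL(3,\R)&3&43a^3+444a^2t+1704at^2+2412t^3\\
 \mathrm{PSp}(4,\R)&4&43a^3+831a^2t+5853at^2+14922t^3\\
 G_2&6&43a^3+1992a^2t+32736at^2+190080t^3
\end{array}
$$

\section{Growth of the least-area sublevels}\label{sec:growth}

In this section $S$ is a closed surface. The upper bound in Theorem~\ref{thm:growth} and the limit at zero follow from Proposition~\ref{prop:mass}. For the lower bound, we use Goldman twists to move a set of known volume into a region that maps to $\cH$ with bounded multiplicity.

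\subsection{The upper bound and small area}

Every $\rho$ with $\mu_{\min}(\rho)\le\Lambda$ has a critical point with $\mu\le\Lambda$. By \eqref{eq:area-formula}, \eqref{eq:mass}, and positivity of the $A_k$,
\begin{equation}\label{eq:upper}
 V(\Lambda)\le\int_{\{\mu\le\Lambda\}}\frac{|\omega^N|}{N!}\le CP(\Lambda).
\end{equation}

\begin{prop}\label{prop:small}
As $\Lambda\downarrow0$, we have $V(\Lambda)/P(\Lambda)\to1$.
\end{prop}

\begin{proof}
Let $B'\subset B$ be compact. At a point of the zero section, choose linear fiber coordinates $z_i$ of weights $w_i$ in which $-\omega$ is the standard symplectic form of the fiber. The moment identity gives $\mu=\frac12\sum w_i|z_i|^2+O(|z|^3)$, and the mixed terms of $\omega$ vanish at $z=0$. By radial monotonicity, the sublevels over $B'$ shrink to the zero section. Rescaling $z$ by $\sqrt\Lambda$, we obtain, for each $a$,
\begin{equation}\label{eq:local-limit}
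 \Lambda^{-r}\int_{\{\mu\le\Lambda\}\cap p^{-1}B'}\frac{|(a\beta-\omega)^N|}{N!}\longrightarrow b_0\int_{B'}\frac{|(a\beta-\omega_0)^d|}{d!}.
\end{equation}
Take $a=2(E_0+1)$, subtract this from \eqref{eq:Q-leading}, and use \eqref{eq:domination}. The result is
$$
 \limsup_{\Lambda\downarrow0}\Lambda^{-r}\int_{\{\mu\le\Lambda\}\setminus p^{-1}B'}\frac{|\omega^N|}{N!}\le b_0\int_{B\setminus B'}\frac{(a\beta-\omega_0)^d}{d!},
$$
and the right side tends to zero as $B'$ exhausts $B$. Together with \eqref{eq:upper} and the case $a=0$ of \eqref{eq:local-limit}, this gives
$$
 \limsup_{\Lambda\downarrow0}\Lambda^{-r}V(\Lambda)\le b_0\int_B\frac{\omega_0^d}{d!}=\frac{A_0}{r!}.
$$

For small $\Lambda$, every point over $B'$ with $\mu\le\Lambda$ is the unique minimum of its energy. Otherwise there would be points $y_i\to(X,0)$ in $\cW$, and points $y_i'\ne y_i$ in $\cW$ with the same holonomy and $\mu(y_i')\le\mu(y_i)$. By (H1) and (H3), a subsequence of $y_i'$ converges. Its limit has $\mu=0$ and the holonomy of $(X,0)$, so it equals $(X,0)$. This contradicts the local injectivity in Proposition~\ref{prop:index}.

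Thus $V(\Lambda)$ is at least the integral of $|\omega^N|/N!$ over $\{\mu\le\Lambda\}\cap p^{-1}B'$. By \eqref{eq:local-limit} and exhaustion, $\liminf\Lambda^{-r}V(\Lambda)\ge A_0/r!$.
\end{proof}

\subsection{Sizes and lengths}

Fix $X_0\in\cT$ and a finite symmetric generating set of $\pi_1S$. Put
$$
 |\rho|=1+\inf_{o\in G/K}\max_\gamma\operatorname{dist}(o,\rho(\gamma)o),
$$
where $\gamma$ runs over the generators.

\begin{lem}\label{lem:size}
We have $c|\rho|^2\le E_\rho(X_0)\le C|\rho|^2$. For large $R$, the subset $\{|\rho|\le R\}$ of $\Hit$ has Goldman volume at least $cR^{2N}$.
\end{lem}

\begin{proof}
Triangulate $X_0$. Send the vertices of the lifted triangulation equivariantly into the orbit of a nearly optimal point $o$, and extend by geodesic coning. Nonpositive curvature makes this map $C|\rho|$-Lipschitz, which proves the upper bound. The Bochner and mean value inequalities bound the energy density of the harmonic map by $CE_\rho(X_0)$. With $E_\rho\ge E_0$, this proves the lower bound.

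By Proposition~\ref{prop:variation}, the reduction in Section~\ref{sec:reduction} applies to the whole fiber of $\cB$ over $X_0$, with a point as base. It shows that $\{\rho:E_\rho(X_0)\le E_0+\Lambda\}$ has volume $\prod_{j\ge1}(2\pi/m_j)^{r_j}\Lambda^N/N!$.
\end{proof}

A continuous semialgebraic function on a closed semialgebraic set has at most polynomial growth \cite[Proposition~2.6.2]{BCR}. The Hitchin homomorphisms form such a set in a power of $\operatorname{End}(\fg)$. Consequently,
\begin{equation}\label{eq:semialgebraic}
 |f(\rho)|\le e^{C_f|\rho|}
\end{equation}
for every continuous semialgebraic function $f$ of Hitchin homomorphisms that is invariant under conjugation.

Let $\fa\subset\fp$ be a Cartan subspace. For $\gamma\ne1$, the element $\rho(\gamma)$ is conjugate to $\exp\lambda_\rho(\gamma)$, with $\lambda_\rho(\gamma)$ in the open Weyl chamber. Its attracting and repelling flags are values of an equivariant boundary map that sends distinct points to transverse flags \cite{Labourie06,FG,GLW}.

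For $1\le j\le l$, choose an irreducible representation $\mathsf V_j$ of $G$ whose highest weight is a positive multiple of the $j$-th fundamental weight. Let $\delta_j\in\fa^*$ be its highest weight minus its lowest weight, and put
$$
 \ell_\rho(\gamma)=\sum_j\delta_j(\lambda_\rho(\gamma)).
$$
Hitchin representations are positively ratioed \cite[Corollary~B]{BGLPW}. By \cite[Theorem~1.1]{MZ}, there is therefore a geodesic current $\mathfrak m_\rho$ whose intersection number with each $\gamma$ is $\ell_\rho(\gamma)$.

Define the $\rho$-length of a geodesic segment in $\widetilde X_0$ as the $\mathfrak m_\rho$-measure of the geodesics meeting it transversally. For a piecewise geodesic path, add the lengths of the pieces. A segment contained in one period of the axis of $\gamma$ has $\rho$-length at most $2\ell_\rho(\gamma)$. Every path from a point $y$ to $\gamma y$ has $\rho$-length at least $\ell_\rho(\gamma)$, because a geodesic crossing the axis of $\gamma$ must cross one of the $\langle\gamma\rangle$-translates of the path.

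\subsection{Goldman twists}

Let $\cP=\{\alpha_1,\dots,\alpha_d\}$ be an oriented geodesic pants decomposition of $X_0$. For $v\in\fa^d$, let $T_v$ be the generalized twist along $\cP$. Up to sign, it is the time-one Hamiltonian flow of $\sum_i\langle v_i,\lambda_\rho(\alpha_i)\rangle$, so it preserves Goldman volume \cite{Goldman86}.

Its effect is as follows. Write $\alpha=\alpha_i$, and normalize $\rho(\alpha)=\exp\lambda_\rho(\alpha)$. Suppose that $\gamma_1$ and $\gamma_2$ stabilize the lifted pairs of pants on the left and right of the axis of $\alpha$, respectively. Then, up to conjugation, $T_v\rho$ sends $(\gamma_1,\alpha,\gamma_2)$ to
$$
 \bigl(\rho(\gamma_1),\ \rho(\alpha),\ e^{v_i}\rho(\gamma_2)e^{-v_i}\bigr).
$$
The Dehn twist about $\alpha_i$ acts on $\rho$ as the twist with $v_i=\pm\lambda_\rho(\alpha_i)$ and all other entries zero.

\begin{lem}\label{lem:twist}
There is a constant $C$, depending on $\cP$, with the following properties for all $\rho$, $v$, and $i$.
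\begin{enumerate}
\item[(a)] $|T_v\rho|\le C(|\rho|+|v|)$.
\item[(b)] $|\delta_j(v_i)|\le C(|\rho|+|T_v\rho|)$ for all $j$.
\item[(c)] If a simple closed geodesic $\gamma$ crosses $\alpha_i$, there is $k\in\Z$ such that
$$
 |\delta_j(v_i+k\lambda_\rho(\alpha_i))|\le C\bigl(|\rho|+\ell_{T_v\rho}(\gamma)\bigr)\quad\text{for all }j .
$$
\end{enumerate}
\end{lem}

\begin{proof}
The twist lifts to a continuous semialgebraic map of the homomorphism $\rho$ and of $(e^{v_1},\dots,e^{v_d})$. Polynomial growth gives (a).

Write $\alpha=\alpha_i$, and take $\gamma_1,\gamma_2$ as above, neither being a power of $\alpha$. Let $\Pi^+$ and $\Pi^-$ be the projections of $\mathsf V_j$ onto the highest and lowest eigenlines of $\rho(\alpha)$, along the other eigenspaces. Put
$$
 \Theta^\pm(\rho;\gamma_1,\gamma_2)=\tr_{\mathsf V_j}\bigl(\Pi^\pm\rho(\gamma_1)\,\Pi^\mp\rho(\gamma_2)\bigr).
$$
This is a product of two extreme matrix coefficients. Neither $\gamma_1$ nor $\gamma_2$ fixes an endpoint of the axis of $\alpha$, so both coefficients are nonzero by transversality. Applying \eqref{eq:semialgebraic} to $\Theta^\pm$ and its reciprocal gives
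\begin{equation}\label{eq:theta-size}
 \bigl|\log|\Theta^\pm(\rho;\gamma_1,\gamma_2)|\bigr|\le C|\rho|
\end{equation}
for fixed $\gamma_1,\gamma_2$. The description of the twist gives
\begin{equation}\label{eq:theta-twist}
 \Theta^\pm(T_v\rho;\gamma_1,\alpha^k\gamma_2\alpha^{-k})=e^{\mp\delta_j(v_i+k\lambda_\rho(\alpha))}\,\Theta^\pm(\rho;\gamma_1,\gamma_2).
\end{equation}
With $k=0$, these two formulas prove (b).

For (c), put $\rho'=T_v\rho$ and $L=|\rho|+\ell_{\rho'}(\gamma)$. Let a lift of $\gamma$ cross the axis of $\alpha$ at $y$. Follow it to the left and to the right until it next meets lifts of curves of $\cP$, at points $y_1$ and $y_2$. Each segment $[y,y_1]$, $[y,y_2]$ lies in one period of $\gamma$ and projects to an essential simple arc in a pair of pants. There are only finitely many isotopy classes of such arcs. After translating by a power of $\alpha$, we may therefore assume that $y_1$ and $y_2$ lie on the axes of $\gamma_1$ and $\gamma_2'=\alpha^k\gamma_2\alpha^{-k}$. Here $\gamma_1,\gamma_2$ represent pants curves and belong to a finite list depending only on $\cP$.

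The pants curves have the same lengths for $\rho'$ as for $\rho$, and these are at most $C|\rho|$. Thus the path $y,y_1,\gamma_1y_1,\gamma_1y$ has $\rho'$-length at most $CL$. There are similar paths from $y$ to $\gamma_2'y$ and to $\alpha y$. Concatenating their translates gives
$$
 \ell_{\rho'}(\alpha^a\gamma_1\alpha^b\gamma_2')\le CL,\qquad0\le a,b<\dim\mathsf V_j .
$$
The $\rho'$-traces of these words on $\mathsf V_j$ are therefore at most $e^{CL}$ in absolute value.

The extreme eigenvalues of $\rho'(\alpha)$ are simple. So $\Pi^\pm$ are polynomials in $\rho'(\alpha)$ of degree less than $\dim\mathsf V_j$, whose coefficients are continuous semialgebraic functions of the characteristic polynomial. That polynomial is unchanged by the twist, so the coefficients are bounded by $e^{C|\rho|}$. Hence $|\Theta^\pm(\rho';\gamma_1,\gamma_2')|\le e^{CL}$. Using both signs in \eqref{eq:theta-size} and \eqref{eq:theta-twist} proves (c).
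\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By \eqref{eq:upper}, Proposition~\ref{prop:small}, and monotonicity of $V$, it remains to prove $V(\Lambda)\ge c\Lambda^N$ for large $\Lambda$. For $\PSL(3,\R)$ this follows from $V=P$ and $A_d>0$.

For every other group of rank at least two, the opposition involution has at least two orbits on the simple roots. We may then assume that $\delta_1$ and $\delta_2$ are linearly independent. Choose $v_0\in\fa$ with $\delta_1(v_0)=1$ and $\delta_2(v_0)=-1$. Write $T^t_\cP$ for the twist with $v_i=tv_0$ for all $i$, where $t>0$. Both $\delta_1$ and $\delta_2$ are positive on the open Weyl chamber. In Lemma~\ref{lem:twist}(c), take $j=1$ if $k\ge0$ and $j=2$ if $k<0$. This gives
\begin{equation}\label{eq:bulge}
 t\le C\bigl(|\rho|+\ell_{T^t_\cP\rho}(\gamma)\bigr)
 \quad\text{for every simple closed geodesic }\gamma\notin\cP .
\end{equation}

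Take two pants decompositions $\cP'$ and $\cP$ with no common curve. For large $R$, put
$$
 U_1=T_{\cP'}^{K_1R}\{|\rho|\le R\},\qquad U=T_\cP^{K_2R}U_1 .
$$
By \eqref{eq:bulge}, the constant $K_1$ can be chosen so that every curve of $\cP$ has length at least $R$ on $U_1$. By Lemma~\ref{lem:twist}(a), these lengths and $|\rho|$ are at most $C_1R$ on $U_1$. Next choose $K_2$ so that, on $U$, every simple closed geodesic outside $\cP$ has length greater than $C_1R$. On $U$ the curves of $\cP$ still have lengths in $[R,C_1R]$, and $|\rho|\le C_2R$. All constants are independent of $R$. By Lemma~\ref{lem:size}, the volume of $U$ is at least $cR^{2N}$.

A mapping class that carries a point of $U$ into $U$ must preserve $\cP$, since $\cP$ is the set of simple closed geodesics of length at most $C_1R$. Products of Dehn twists about $\cP$ form a subgroup of finite index in its stabilizer. If such a product, with exponents $n_i$, relates two points of $U$, then Lemma~\ref{lem:twist}(b), summed over $j$, gives $|n_i|R\le CR$. Hence $U\to\cH$ has multiplicity bounded independently of $R$.

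Finally, $\mu_{\min}\le CR^2$ on $U$ by Lemma~\ref{lem:size}. Therefore $V(CR^2)\ge cR^{2N}$.
\end{proof}

\section{Failure of the least-area formula in higher rank}\label{sec:failure}

When $\cT$ has complex dimension one, the difference $P-V$ has a sign, and a single unstable minimal surface makes it nonzero. We construct such a surface from Euclidean Weierstrass data, following the strategy of \cite{MSS,SS}. We need an invariant variation, and our Higgs fields need not be generically semisimple, so we give the argument in full.

\subsection{An unstable minimal surface}

\begin{prop}\label{prop:unstable}
Under the hypotheses of Theorem~\ref{thm:failure}, some $E_\rho$ has a critical point at which its Hessian has a negative direction.
\end{prop}

\begin{proof}
\emph{The Euclidean data.} On the genus three curve $y^2=z^8+14z^4+1$, consider the Weierstrass data of the Schwarz surface,
$$
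 (1-z^2,\ \ii(1+z^2),\ 2z)\,\frac{\dd z}y .
$$
This is a nowhere vanishing holomorphic one-form with isotropic values in $\C^3$ and linearly independent components. The binary tetrahedral group preserves the octic. It acts on the curve by
$$
 (z,y)\longmapsto\Bigl(\frac{az+b}{cz+e},\ \frac y{(cz+e)^4}\Bigr),\qquad ae-bc=1 .
$$
The action factors through the tetrahedral rotation group $\mathfrak A_4\subset\mathrm{SO}(3)$, and the one-form is equivariant. The twelve points over the vertices of the octahedron have stabilizers of order two, and the eight branch points have stabilizers of order three. By Riemann--Hurwitz, the quotient is a sphere with cone orders $(2,2,3,3)$.

The Dynkin diagram of $G$ contains a subdiagram of type $A_3$, $B_3$, or $C_3$. Its coroots span a subspace $\fa_0\subset\fa$, on which its Weyl group contains a tetrahedral rotation group. Identify $\R^3$ isometrically with $\fa_0$ so that this group is $\mathfrak A_4$. Evaluating invariant polynomials on the one-form gives invariant differentials $q=(q_j)$, with $q_1=0$. They descend to the sphere with pole orders allowed by $(2,2,3,3)$. These orders are also allowed by the cone orders of $S$, suitably assigned. We obtain a nonzero point $(X,q)\in\cW$.

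In a local coordinate $z$ on $X$, write a branch of the one-form as $\phi\,\dd z$. Let $\mathbf n\in\fa_0$ be its oriented unit normal.

\emph{The second variation.} The energy of a map $f$ in the conformal structure $|\dd z+\nu\,\dd\bar z|^2$ is $2\int|f_{\bar z}-\nu f_z|^2/(1-|\nu|^2)$, with Lebesgue measure in $z$. Suppose that $f$ is conformal and harmonic, with $f_z=\varphi$. Deform it along geodesics with initial velocity $W$, and use the Beltrami coefficient $\epsilon\nu$. The first derivative of the energy vanishes, and the second derivative is
$$
 \mathcal Q(\varphi,W,\nu)=\int4|\nabla_zW|^2+4|[\varphi,W]|^2+8|\nu|^2|\varphi|^2-16\re\bigl(\nu\langle\nabla_zW,\varphi\rangle\bigr).
$$
Since $E_\rho$ is an infimum over maps, a negative value of $\mathcal Q$ gives a negative direction of its Hessian.

In $\fa_0$ the bracket is zero. Take $W=\zeta\mathbf n$ and $\nu=\overline{\langle W_z,\phi\rangle}/|\phi|^2$, where $\zeta$ is a real function on $X$. The vector $\mathbf n_z$ is a multiple of $\bar\phi$, so
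$$
 \mathcal Q(\phi,W,\nu)=4\int|\zeta_z|^2-\zeta^2|\mathbf n_z|^2 .
$$
Let $\Sigma\subset\fa_0^*$ consist of $0$ and the restrictions of the roots. Let $X'$ be the complement of the cone points and of the points where two distinct elements of $\Sigma$ agree on $\phi$. Since the components of $\phi$ are independent, $X\setminus X'$ is finite. The normal $\mathbf n$ is not constant, so a logarithmic cutoff gives $\zeta\in C_c^\infty(X')$ with $\mathcal Q(\phi,W,\nu)<0$.

\emph{Passage to high energy.} On a disc in $X'$, write $\Phi_{t\cdot q}=t\phi_t\,\dd z$. The semisimple part of $\phi_t$ is pointwise conjugate to $\phi$. By Simpson's estimate \cite[Lemma~2.7]{Simpson92}, \cite[\S2.1]{Mochizuki}, the norm of a Higgs field in its harmonic metric is at most $C(1+M)$ when its eigenvalues are bounded by $M$. Thus $\phi_t$ is locally bounded as $t\to\infty$.

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be an orthonormal basis of $\fa_0$. Consider the endomorphism which acts by $\alpha(\epsilon_a)$ on the generalized $\alpha(\phi)$-eigenspace of $\ad\phi_t$, for each $\alpha\in\Sigma$. It equals $\ad s_a$, where $(s_1,s_2,s_3)$ is pointwise conjugate to $(\epsilon_1,\epsilon_2,\epsilon_3)$. By Hermite interpolation, it is an odd polynomial in $\ad\phi_t$, with holomorphic coefficients independent of $t$. So the $s_a$ are locally bounded holomorphic sections of $\fp_\C$ that commute with $\phi_t$. They satisfy $\langle s_a,s_b\rangle=\delta_{ab}$, and $\sum\phi^as_a$ is the semisimple part of $\phi_t$.

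For a holomorphic section $\sigma$ commuting with $\phi_t$, Hitchin's equation gives
\begin{equation}\label{eq:bochner}
 \partial_z\partial_{\bar z}|\sigma|^2=|\nabla_z\sigma|^2+t^2|[\bar\phi_t,\sigma]|^2 .
\end{equation}
Take $\sigma=\phi_t$ and integrate against a cutoff function. This shows that $[\bar\phi_t,\phi_t]\to0$ in $L^2_{\mathrm{loc}}$. If $\ad\phi_t$ is normal at a point, then it is semisimple there, and each $\ad s_a$ is self-adjoint. By compactness of bounded sets of matrices, it follows that
$$
 \phi_t-\sum_a\phi^as_a\to0,\qquad s_a-\bar s_a\to0,\qquad|s_a|^2\to1,
$$
locally boundedly and in measure. Now take $\sigma=s_a$ in \eqref{eq:bochner}, subtract $1$ from $|s_a|^2$, and integrate against a cutoff again. We obtain
$$
 \nabla_zs_a\to0,\qquad t[\bar\phi_t,s_a]\to0\qquad\text{in }L^2_{\mathrm{loc}} .
$$

Put $W_t=\zeta\sum_a\mathbf n^a\re s_a$. A change of the branch of $\phi$ rotates $(\mathbf n^a)$ and $(s_a)$ by the same element of $\mathfrak A_4$. Hence $W_t$ is a well-defined real section with compact support in $X'$. The limits above give
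$$
 \mathcal Q(t\phi_t,W_t,\nu/t)\longrightarrow\mathcal Q(\phi,W,\nu)<0 .
$$
For large $t$, the representation $\hol(X,t\cdot q)$ therefore has the required property.
\end{proof}

\subsection{Comparison of the two volumes}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
The energy is plurisubharmonic on Teichm\"uller space \cite{Toledo}, \cite[Theorem~C]{CTW}. Since $d=1$, its Hessian at a critical point has nonnegative trace, so there are no critical points of index two. The critical point in Proposition~\ref{prop:unstable} is therefore a nondegenerate saddle. It persists for all $\rho$ in a nonempty open set $O\subset\Hit$.

Suppose that $E_\rho$ is Morse. Then $\cT$ is homotopy equivalent to a graph with a vertex for each minimum and an edge for each saddle, and the sublevel sets correspond to subgraphs. The graph is a tree, because $\cT$ is contractible. Hence $\chi_\rho(\Lambda)$ is the number of components of the sublevel set. It is at least $1$ when $\mu_{\min}(\rho)\le\Lambda$, and Corollary~\ref{cor:euler} gives $V\le P$.

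If moreover $\rho\in O$, then $\chi_\rho(\Lambda)\ge2$ on an interval just below the value of a saddle. Indeed, the corresponding edge would otherwise close a cycle. By Fubini's theorem, $P-V$ is positive on a set of positive measure, and
$$
 Z(s)-Z^{\min}(s)=s\int_0^\infty e^{-s\Lambda}\bigl(P(\Lambda)-V(\Lambda)\bigr)\,\dd\Lambda>0 .
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACV} D.~Abramovich, A.~Corti, and A.~Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem{AT} R.~Adler and J.~Taylor, \emph{Random fields and geometry}, Springer, 2007.

\bibitem{ALS} D.~Alessandrini, G.-S.~Lee, and F.~Schaffhauser, \emph{Hitchin components for orbifolds}, arXiv:1811.05366.

\bibitem{AKKLJ} H.~An, H.~Kim, M.~Kim, S.~Lee, and H.~Jung, \emph{The thick part of the $\mathrm{PSL}_n(\mathbb R)$-Hitchin--Riemann moduli space has infinite volume}, arXiv:2607.06554.

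\bibitem{BGLPW} J.~Beyrer, O.~Guichard, F.~Labourie, B.~Pozzetti, and A.~Wienhard, \emph{Positivity, cross-ratios, photons, and the Collar Lemma}, arXiv:2409.06294.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Cao} S.~Cao, \emph{Localization and recursion of weighted Goldman volume on $\mathrm{SL}(3,\mathbb R)$-Hitchin component}, arXiv:2610.37317.

\bibitem{CMS} D.~Chen, M.~M\"oller, and A.~Sauvaget, \emph{Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials}, Duke Math. J. \textbf{172} (2023).

\bibitem{Chiodo} A.~Chiodo, \emph{Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots}, Compos. Math. \textbf{144} (2008).

\bibitem{CTW} B.~Collier, J.~Toulisse, and R.~Wentworth, \emph{Higgs bundles, isomonodromic leaves and minimal surfaces}, arXiv:2512.07152.

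\bibitem{DDKP} P.~Deb, A.~Dhochak, P.~Kumar, and S.~Prasad, \emph{Persistent critical points and Morse energies for Hitchin representations}, arXiv:2611.38582.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell, and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem{DH} J.~Duistermaat and G.~Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. \textbf{69} (1982).

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006).

\bibitem{Goldman84} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984).

\bibitem{Goldman86} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

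\bibitem{GLW} O.~Guichard, F.~Labourie, and A.~Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem{Hitchin92} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology \textbf{31} (1992).

\bibitem{Hitchin26} N.~Hitchin, \emph{A universal Higgs bundle moduli space}, arXiv:2603.21712.

\bibitem{Labourie06} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006).

\bibitem{Labourie08} F.~Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem{Labourie17} F.~Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. \textbf{185} (2017).

\bibitem{LLSS} Li, Liu, Su, and Sun, preprint (2026), as reported in \cite[\S1.1]{Cao}.

\bibitem{Loftin} J.~Loftin, \emph{Affine spheres and convex $\mathbb{RP}^n$-manifolds}, Amer. J. Math. \textbf{123} (2001).

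\bibitem{MSS} V.~Markovi\'c, N.~Sagman, and P.~Smillie, \emph{Unstable minimal surfaces in $\mathbb R^n$ and in products of hyperbolic surfaces}, arXiv:2206.02938.

\bibitem{MZ} G.~Martone and T.~Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. \textbf{94} (2019).

\bibitem{Mochizuki} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016).

\bibitem{Mumford77} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem{Mumford83} D.~Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and geometry II, Birkh\"auser, 1983.

\bibitem{Royden} H.~Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971.

\bibitem{SS} N.~Sagman and P.~Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv:2208.04885.

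\bibitem{Schoen} R.~Schoen, \emph{The role of harmonic mappings in rigidity and deformation problems}, in Complex geometry (Osaka, 1990), Dekker, 1993.

\bibitem{Simpson88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{Simpson92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{Sun} Z.~Sun, \emph{Volume of the moduli space of unmarked bounded positive convex $\mathbb{RP}^2$ structures}, preprint (2020).

\bibitem{Tamburelli} A.~Tamburelli, \emph{Global comparison of pseudo-K\"ahler structures on the $\mathrm{SL}(3,\mathbb R)$-Hitchin component}, arXiv:2607.20334.

\bibitem{Toledo} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012).

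\bibitem{White} B.~White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. \textbf{36} (1987).

\bibitem{Wolpert85} S.~Wolpert, \emph{On obtaining a positive line bundle from the Weil--Petersson class}, Amer. J. Math. \textbf{107} (1985).

\bibitem{Wolpert90} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990).

\end{thebibliography}

\end{document}
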